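# The sharp upper bound in the Turaev–Viro volume conjecture for fibered 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Detcherry and Kalfagianni proved that the exponential growth rate of the Turaev–Viro invariants satisfies $LTV(M)\le C\|M\|$ with $C\approx 8.36\times10^9$. The Chen–Yang conjecture predicts the constant $v_3\approx1.015$. We prove the inequality with this optimal constant for every 3-manifold that fibers over the circle. For arbitrary 3-manifolds with empty or toroidal boundary we lower the constant to $15500$.

## 1. Introduction

Manifolds are oriented, $r\ge3$ is odd, and $q=e^{2\pi i/r}$. For a compact 3-manifold $M$ with empty or toroidal boundary, put
$$LTV(M)=\limsup_{r\to\infty}\frac{2\pi}{r}\log|TV_r(M)|.$$
Let $\|M\|$ be the Gromov norm. Let $v_3=1.01494\ldots$ and $v_8=3.66386\ldots$ be the volumes of the regular ideal tetrahedron and octahedron. The conjecture of Chen and Yang [CY], as extended in [DK], says that $LTV(M)=v_3\|M\|$.

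**Previous results.** Detcherry and Kalfagianni [DK] proved $LTV(M)\le C\|M\|$ with $C\approx8.3581\times10^9$. They obtained much smaller, non-optimal constants for highly twisted links. Belletti, Detcherry, Kalfagianni and Yang [BDKY] found the sharp growth rate of a $6j$-symbol. In the argument of [DK], this gives $C\approx4.04\times10^9$, the best general constant I know of.

The conjecture itself is known for particular families. These include the complements of the figure-eight knot and the Borromean rings [DKY], fundamental shadow link complements [BDKY], their long integral fillings [Sh], and certain gluings of knot exteriors [KMW]. See [KMW] for further references.

**New results.**

**Theorem A.** *Suppose that $M$ fibers over the circle, or more generally that each hyperbolic piece of its prime and JSJ decompositions does. Then*
$$LTV(M)\le v_3\|M\|.$$

This is the upper-bound half of the conjecture for all fibered manifolds, closed or cusped. The constant is optimal, because equality holds for the figure-eight knot complement.

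**Theorem B.** *Every compact oriented $M$ with empty or toroidal boundary satisfies*
$$LTV(M)\le 15500\,\|M\|.$$
*If every hyperbolic piece has positive first Betti number, as for link complements in $S^3$, then $LTV(M)\le5000\,\|M\|$.*

**Corollary C.** *Let $\phi$ be a pseudo-Anosov map of a closed surface, with mapping torus $M_\phi$. Let $\lambda_r$ be the spectral radius of $\phi$ in the $SO(3)$ quantum representation at $A=e^{i\pi/r}$. Then $\limsup\frac{4\pi}{r}\log\lambda_r\le\operatorname{Vol}(M_\phi)$.*

I do not prove the optimal constant for general non-fibered manifolds, nor any lower bound.

**Method.** The proof of Theorem A has three parts.

1. A version of the growth rate that is uniform over finite covers is multiplicative under covers induced from free groups (§3). The proof uses Kempf–Ness theory, in the form developed by Zhang and by Franks and Walter [FW]. Compare the canonical form for tensor networks in [A+].
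2. A single $6j$-symbol can have growth rate $v_8$, but a long sequence of flips has growth rate at most $v_3$ per flip (§4). The proof compares the TQFT with the quantum Teichmüller representations of Bonahon, Liu and Wong [BL, BW2].
3. A compact region in a hyperbolic manifold with free fundamental group has a finite cover that immerses almost isometrically in any given closed hyperbolic 3-manifold (§6). This idea is Bowen's [Bo]. We choose a target whose volume is nearly $v_3$ per flip (§5).

Transferring efficient triangulations between manifolds is also the strategy used for stable integral simplicial volume in [FLPS].

The proof of [DK, Theorem 1.1] shows that
$$LTV(M)\le\sum_i LTV(M_i),\tag{1}$$
where the $M_i$ are the hyperbolic pieces of $M$. Since $v_3\|M\|=\sum_i\operatorname{Vol}(M_i)$, it suffices to treat hyperbolic manifolds. The hyperbolic pieces of a fibered manifold are fibered, by the Nielsen–Thurston classification.

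## 2. State sums

Put $A=e^{i\pi/r}$, $[n]=(q^n-q^{-n})/(q-q^{-1})$ and $\eta=2\sin(2\pi/r)/\sqrt r$. Colors lie in $\{0,2,\dots,r-3\}$. We use the theta and tetrahedral coefficients of [KL], and fix a square root of each admissible theta coefficient. Triangulations need not be simplicial complexes.

The weight $w(\sigma)$ of a tetrahedron with colored edges is its tetrahedral coefficient divided by the square roots of the thetas of its four faces. Inadmissible colorings have weight zero. Uniformly in the colors, [BDKY] gives
$$\log|w(\sigma)|\le\frac r{2\pi}v_8+O(\log r).\tag{2}$$
The estimate of quantum factorials in [DK, §4] shows that admissible thetas, and quantum binomial coefficients with top entry less than $r$, have modulus $e^{O(r)}$. Also $|[n]|=r^{O(1)}$ for $0<n<r$. These last two estimates are two-sided.

Let $N$ be a compact 3-manifold with triangulated boundary, and let $c$ be an admissible coloring of the boundary edges. Extend the triangulation over $N$, with $v$ interior vertices, and set
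$$Z_r(N,c)=\eta^{2v}\sum_{\tilde c}\ \prod_{e\text{ interior}}[\tilde c(e)+1]\ \prod_\sigma w(\sigma),$$
where $\tilde c$ runs over the extensions of $c$. This does not depend on the extension of the triangulation [TV].

The same sum for a closed or ideally triangulated $M$ is $TV_r(M)$. Other conventions differ by a power of 2 independent of $r$. When $\partial M$ is empty or toroidal, $|TV_r(M)|=|RT_r(DM)|$, where $RT_r$ is the $SO(3)$ invariant of [BHMV] and $DM$ is the double [DKY]. Here $DM=M\sqcup\overline M$ if $M$ is closed. Hence $|TV_r(DM)|=|TV_r(M)|^2$.

Define
$$b_r(N)=\sup_{N'\to N}\ \max_c\frac{\log|Z_r(N',c)|}{\deg(N'\to N)},\qquad \beta(N)=\limsup_{r\to\infty}\frac{2\pi}r\,b_r(N).$$
The supremum is over all finite covers of constant degree, connected or not. The maximum is over all admissible colorings of the lifted boundary triangulation.

For $M$ with empty or toroidal boundary, define $UTV(M)$ in the same way, using $TV_r(M')$ in place of $Z_r(N',c)$.

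**Lemma 2.1.**

(a) *$LTV(M)\le UTV(M)$ and $2\,UTV(M)\le\beta(DM)$. If $M$ is closed, then $UTV(M)=\beta(M)$.*

(b) *If $N$ is obtained from $N_1,\dots,N_k$ by gluing boundary triangles in pairs, then $\beta(N)\le\sum\beta(N_i)$. A Pachner move on $\partial N$ increases $\beta(N)$ by at most $v_8$.*

(c) *If a link complement $M\setminus L$ has a closed or ideal triangulation with $t$ tetrahedra, then $UTV(M)\le v_8t$.*

*Proof.* Part (a) is immediate.

For (b), pull the decomposition back to a cover of degree $d$. The state sum of the cover is obtained from those of the pieces by summing over the colors of $O(d)$ edges, with weights of size $r^{O(d)}$. A Pachner move attaches one tetrahedron, which has $\beta\le v_8$ by (2).

For (c), Dehn filling does not increase $TV_r$, for any $r$ [DK, §5]. Apply this in each cover, and bound the state sum of the link complement term by term using (2). ∎

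We will prove the following statement.

**Theorem 2.2.** *Every fibered hyperbolic 3-manifold of finite volume satisfies $UTV(M)\le\operatorname{Vol}(M)$.*

Together with (1), this gives Theorem A. It also gives Corollary C, since the TQFT trace formula yields $\lambda_r^2=\limsup_k|TV_r(M_{\phi^k})|^{1/k}$.

## 3. Covers induced from free groups

Let $F$ be the free group on $s_1,\dots,s_\ell$. Let $W=W_1\otimes\dots\otimes W_\ell$ be a tensor product of finite-dimensional Hilbert spaces, and let $T\in\operatorname{End}(W)$.

Given a finite right $F$-set $\Omega$, put a copy of $T$ at each $\omega\in\Omega$. Contract the output $W_i$ at $\omega$ with the input $W_i$ at $\omega s_i$. Call the resulting number $T(\Omega)$. For a one-point set it is $\operatorname{tr}T$.

**Lemma 3.1.** *Let $\Omega_0$ be a nonempty finite $F$-set. Suppose that $|T(\Omega)|\le B^{|\Omega|}$ whenever the finite $F$-set $\Omega$ maps equivariantly onto $\Omega_0$ with fibers of constant size. Then $|\operatorname{tr}T|\le B\dim W$.*

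*Proof.* Conjugation by $\prod GL(W_i)$ preserves every $T(\Omega)$. So we may replace $T$ by an element of least Hilbert–Schmidt norm in the closure of its orbit. We may assume that this element is nonzero and, after scaling $T$ and $B$, that $\|T\|=1$. Differentiating the norm gives
$$\operatorname{tr}(\xi TT^*)=\operatorname{tr}(\xi T^*T)\quad\text{for all }\xi\in\operatorname{End}(W_i).\tag{3}$$

Let $d=|\Omega_0|$ and $v=T^{\otimes\Omega_0}$. Let $K$ be the product of one unitary group $U(W_i)$ for each bond $(\omega,\omega s_i)$ of $\Omega_0$. Each factor acts on the output and the input joined by its bond. By (3), $\langle\xi v,v\rangle=0$ for all $\xi\in\operatorname{Lie}K$.

Put $f(k)=\langle kv,v\rangle$. If $P$ denotes orthogonal projection onto the $K$-invariants, then
$$\|Pv^{\otimes n}\|^2=\int_Kf(k)^n\,dk.$$
The set $L=\{|f|=1\}$ is the stabilizer of the line $\mathbb Cv$. On $L$ the function $f$ is a character with zero derivative, so it has finite order $e$. Thus $f^e$ descends to $K/L$, where it has modulus less than 1 away from the base point. Near that point,
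$$f(\exp\xi)=1-\tfrac12\|\xi v\|^2+O(|\xi|^3),$$
and the quadratic form is positive definite on a complement of $\operatorname{Lie}L$. Laplace's method gives
$$\|Pv^{\otimes n}\|^2\sim c\,n^{-\dim(K/L)/2},\qquad c>0,\tag{4}$$
as $n\to\infty$ through multiples of $e$.

Now consider one bond. By Schur–Weyl duality, $W_i^{\otimes n}=\bigoplus V_\lambda\otimes S_\lambda$, where the $S_\lambda$ are irreducible representations of the symmetric group. An invariant endomorphism has the form $x=\bigoplus 1\otimes x_\lambda$. By Schur orthogonality,
$$\frac1{n!}\sum_{\pi}|\operatorname{tr}(x\pi)|^2=\sum_\lambda\frac{(\dim V_\lambda)^2}{\dim S_\lambda}\|x_\lambda\|^2\ \ge\ (\dim W_i)^{-n}\|x\|^2 .$$
So the projection onto the invariants in $\operatorname{End}(W_i^{\otimes n})$ is at most $(\dim W_i)^n\frac1{n!}\sum_\pi|\pi\rangle\langle\pi|$, as a positive operator.

Tensor these inequalities over all bonds. Pairing $v^{\otimes n}$ with one permutation for each bond gives $T(\Omega)$ for an $n$-fold cover $\Omega\to\Omega_0$. Therefore
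$$\|Pv^{\otimes n}\|^2\le(\dim W)^{dn}B^{2dn}.$$
Comparison with (4) gives $B^2\dim W\ge1$. Hence $|\operatorname{tr}T|\le(\dim W)^{1/2}\le B\dim W$. ∎

Call a finite cover of a connected manifold $N$ a *free cover* if it is associated with a homomorphism $\pi_1N\to F$ and a finite $F$-set. Cyclic covers defined by a homomorphism to $\mathbb Z$ are examples.

**Proposition 3.2.** *If $N'\to N$ is a free cover of degree $d$, then $\beta(N')=d\,\beta(N)$. The same holds for $UTV$.*

*Proof.* The inequality $\le$ follows from the definition. For the converse, triangulate $N$ and let $\hat N\to N$ be the principal $F$-cover. Write $N_\Omega=\Omega\times_F\hat N$, so that $N'=N_{\Omega_0}$.

Choose an equivariant map $p$ from the simplices of $\hat N$ to the vertex set $F$ of the Cayley tree. For an interior edge $e$ of $\hat N$, let $K_e$ be the finite subtree spanned by $p(e)$ and by $p(\sigma)$ for all tetrahedra $\sigma\supset e$. Let $E_i$ be the finite set of edges $e$ with $[1,s_i]\subset K_e$. Let $W_i$ have the colorings of $E_i$ as an orthonormal basis.

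Fix a boundary coloring $c$ of $N$. Define $T$ as a sum over all colorings of the finite set $\{e:1\in K_e\}$. Each coloring contributes a matrix unit whose $i$-th output records the colors on $E_i$ and whose $i$-th input records those on $s_i^{-1}E_i$. Its coefficient is the product of the state-sum weights of the simplices in $p^{-1}(1)$.

The group $F$ acts freely on the edges of $\hat N$, and each $K_e$ is connected. So contraction over $\Omega$ leaves exactly one color variable for each interior edge of $N_\Omega$. Thus $T(\Omega)=Z_r(N_\Omega,c)$, with $c$ pulled back. Also $\dim W\le r^\kappa$, where $\kappa=\sum|E_i|$.

Now take any cover $N_1\to N$ of degree $k$ and any boundary coloring $c$ of $N_1$. Perform the same construction on $N_1$, using the pullback of $p$. Then $\dim W\le r^{\kappa k}$. If $\Omega\to\Omega_0$ has degree $n$, then $T(\Omega)$ is a state sum of a cover of $N'$ of degree $kn$. So Lemma 3.1 applies with $B=\exp(k\,b_r(N')/d)$. Taking logarithms and dividing by $k$ gives
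$$b_r(N)\le b_r(N')/d+\kappa\log r.$$
This proves the claim for $\beta$. For $UTV$, use an ideal triangulation and omit the ideal vertices, which carry no weight. ∎

## 4. Sequences of flips

Consider a compact surface with finitely many marked points, each given one of four labels. Call a triangulation with these vertices *proper* if the ends of every edge have different labels. Write $|\tau|$ for the number of triangles.

A flip $\tau\to\tau'$ replaces an interior edge by the other diagonal $e'$ of its quadrilateral. The four sides and two diagonals form a tetrahedron $\sigma$. The *flip matrix* is indexed by admissible colorings $c$ of $\tau$ and $c'$ of $\tau'$. Its entry is $[c'(e')+1]\,w(\sigma)$ if $c$ and $c'$ agree on the common edges, and is zero otherwise.

**Proposition 4.1.** *There is an absolute constant $C_0$ with the following property. If $\tau_0\to\dots\to\tau_n$ are flips of proper triangulations, then every entry $m_{cc'}$ of the product of the flip matrices satisfies*
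$$\log|m_{cc'}|\le n\Big(\frac r{2\pi}v_3+C_0\log r\Big)+C_0\,r\,|\tau_0|.$$

We may double the surface along its boundary, flip on one side only, and treat components separately. So assume that the surface $\bar S$ is closed and connected. Let $g$ be its genus, $V$ its vertex set, and $S=\bar S\setminus V$.

### Norms on the skein algebra

Let $\mathcal S$ be the Kauffman bracket skein algebra of $S$ at $A$. It is graded by $H_1(S;\mathbb Z/2)$. Write $\mathcal S^0$ for its degree zero part, and put $\zeta=A^{-2}$. We use the following published facts.

**(Q1)** [BW1] The quantum trace is a graded embedding $\operatorname{Tr}_\tau:\mathcal S\to\mathcal Z_\tau$ into the balanced Chekhov–Fock algebra. The degree zero part $\mathcal Z_\tau^0$ is a quantum torus. It has one generator $U_e$ for each edge, and the generators commute up to powers of $\zeta^2$.

**(Q2)** [BL, BW1] For a flip, $\operatorname{Tr}_\tau=\Phi\circ\operatorname{Tr}_{\tau'}$ on $\mathcal S^0$, where $\Phi$ is the following substitution. Let $U$ be the generator of the old diagonal.

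- The new diagonal maps to $U^{-1}$.
- For one pair of opposite sides, $YU=\zeta^2UY$ and $Y'\mapsto(1+\zeta U)Y$.
- For the other pair, $YU=\zeta^{-2}UY$ and $Y'\mapsto(1+\zeta U^{-1})^{-1}Y$.
- The remaining generators commute with $U$ and are unchanged.

**(Q3)** [FKL] The center $\mathcal C$ of $\mathcal S$ is generated by the peripheral curves $P_v$ and the Chebyshev elements $T_r(\gamma)$ of simple closed curves. The algebra $\mathcal S$ is a domain, and $\mathcal S\otimes_{\mathcal C}\operatorname{Frac}\mathcal C$ is a central division algebra of dimension $D^2$, where $D=r^{3g-3+|V|}$. Its reduced trace maps $\mathcal S$ into $\mathcal C$.

**(Q4)** [BW2] The algebra $\mathcal Z_\tau$ is Azumaya of rank $D^2$ over its center, which contains $\operatorname{Tr}_\tau(\mathcal C)$. Suppose given a pleated surface along $\tau$ with shear-bend parameters $x_e$, a lift $h$ of its holonomy to $SL_2(\mathbb C)$, and numbers $p_v$ with $T_r(p_v)=-\operatorname{tr}h(P_v)$. Then $\mathcal Z_\tau$ has an irreducible representation $\pi$ of dimension $D$ with
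$$\pi(U_e^r)=x_e,\qquad\pi(\operatorname{Tr}_\tau T_r(\gamma))=-\operatorname{tr}h(\gamma),\qquad\pi(\operatorname{Tr}_\tau P_v)=p_v .$$

Identify the four labels with the vertices of a regular ideal tetrahedron. Each proper triangulation then defines a pleated surface with trivial holonomy. Its parameter $x_e$ is $-1$ if the two vertices opposite $e$ have the same label, and is $e^{\pm2\pi i/3}$ otherwise. An edge flipped between proper triangulations is of the second kind.

The algebra
$$\mathcal B_\tau=\mathcal Z^0_\tau/(U_e^r-x_e)$$
is a twisted group algebra of a finite abelian group. Since $|x_e|=1$, it is a $C^*$-algebra in which all the $U_e$ are unitary. For $a\in\mathcal S^0$, let $\|a\|_\tau$ be the norm of the image of $\operatorname{Tr}_\tau a$ in $\mathcal B_\tau$. This is a submultiplicative seminorm.

**Lemma 4.2.** *For a flip of proper triangulations, $\|a\|_\tau\le r^{O(1)}e^{rv_3/2\pi}\|a\|_{\tau'}$, with an absolute implied constant.*

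*Proof.* In $\mathcal B_\tau$ we have $U^r=x=e^{\pm2\pi i/3}$. Since $r$ is odd,
$$\prod_{y^r=x}(1+\zeta y)=1+x\ne0.$$
So the factors in (Q2) are invertible in $\mathcal B_\tau$. The same identity shows that the $r$-th powers of the generators transform by the classical rules for shear-bend parameters. Hence $\Phi$ induces a homomorphism $\mathcal B_{\tau'}\to\mathcal B_\tau$.

Choose $\kappa$ with $\kappa^r=1+x$. Note that $|\kappa|=1$. By the product formula, there is a nowhere zero function $\Psi$ on $\{y:y^r=x\}$ with
$$\Psi(y)/\Psi(\zeta^2y)=\kappa^{-1}(1+\zeta y).$$
Conjugation by $\Psi(U)$ sends the two types of side generators to $\kappa^{-1}(1+\zeta U)Y$ and $\kappa(1+\zeta^{-1}U)^{-1}Y$, respectively.

It follows that $z\mapsto\Psi(U)^{-1}\Phi(z)\Psi(U)$ sends the new diagonal to $U^{-1}$, and the two types of sides to $\kappa Y$ and $\kappa^{-1}\zeta^{-1}UY$. It leaves the other generators unchanged. All these images are unitary. So this map is a $*$-homomorphism and does not increase norms. Consequently
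$$\|a\|_\tau\le\frac{\max|\Psi|}{\min|\Psi|}\,\|a\|_{\tau'}.$$

A ratio of two values of $|\Psi|$ is a product of fewer than $r$ consecutive factors $|2\sin(t_0+2\pi j/r)|$. The arguments stay at distance at least $\pi/(6r)$ from $\pi\mathbb Z$. Compare the sum of their logarithms with an integral on each interval where $\log|2\sin t|$ is monotone. The logarithm of the ratio is then
$$\frac r{2\pi}\big(\Lambda(t_0)-\Lambda(t_1)\big)+O(\log r)$$
for some $t_1$, where $\Lambda$ is the Lobachevsky function. Finally, $\max\Lambda-\min\Lambda=2\Lambda(\pi/6)=v_3$. ∎

Color each $v\in V$ by $n_v$. Let $\rho_{\mathbf n}$ be the action of $\mathcal S$ on the TQFT space of $\bar S$ with these colored points [BHMV].

**Lemma 4.3.** *For $a\in\mathcal S^0$, every eigenvalue of $\rho_{\mathbf n}(a)$ has modulus at most $\|a\|_\tau$.*

*Proof.* A simple closed curve acts diagonalizably, with eigenvalues of the form $-q^j-q^{-j}$. So $T_r(\gamma)$ acts as $-2$, as observed in [BW3]. Also $P_v$ acts as $p_v=-q^{n_v+1}-q^{-n_v-1}$.

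Apply (Q4) with these $p_v$ and with $h$ trivial. By (Q3), the center $\mathcal C$ acts by the same character in $\rho_{\mathbf n}$ and in $\pi\circ\operatorname{Tr}_\tau$.

Let $\chi_a$ be the reduced characteristic polynomial of $a$. By (Q3) and Newton's identities, its coefficients lie in $\mathcal C$. Moreover $\chi_a(a)=0$ in $\mathcal S$.

Extend scalars to the fraction field of the center of $\mathcal Z_\tau$. Then $\operatorname{Tr}_\tau$ becomes a homomorphism between central simple algebras of the same dimension, hence an isomorphism. So $\chi_a$ maps to the reduced characteristic polynomial of $\operatorname{Tr}_\tau a$. Since $\mathcal Z_\tau$ is Azumaya, specializing $\chi_a$ at the common central character gives the characteristic polynomial of $\pi(\operatorname{Tr}_\tau a)$.

This specialized polynomial annihilates $\rho_{\mathbf n}(a)$. Thus every eigenvalue of $\rho_{\mathbf n}(a)$ is an eigenvalue of $\pi(\operatorname{Tr}_\tau a)$. The restriction of $\pi$ to $\mathcal Z_\tau^0$ factors through $\mathcal B_\tau$, which proves the bound. ∎

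For an admissible coloring $c$ of $\tau$, let $s_c\in\mathcal S$ be the dual trivalent graph colored by Jones–Wenzl idempotents, divided by the square roots of the thetas of its vertices. The colors are even, so $s_c\in\mathcal S^0$.

**Lemma 4.4.** *$\|s_c\|_\tau\le e^{O(r|\tau|)}$, with an absolute implied constant.*

*Proof.* We use the state sum defining $\operatorname{Tr}_\tau$ in [BW1]. Thicken each edge to a bigon containing its idempotent. Place the arcs in each triangle at distinct constant heights. Each bigon then contains an idempotent composed on both sides with framed braids. The idempotent absorbs these braids, up to a scalar of modulus one.

A state assigns a sign to each point where a strand crosses a side of a bigon. So there are $e^{O(r|\tau|)}$ states. For each state, the triangles contribute zero or a monomial whose coefficient has modulus one.

The bigon of $e$ contributes a matrix entry of the Jones–Wenzl idempotent acting on $(\mathbb C^2)^{\otimes c(e)}$. Such an entry is either zero or, up to a scalar of modulus one, the reciprocal of a quantum binomial coefficient [FK]. Monomials have norm one in $\mathcal B_\tau$. The estimates for binomials and thetas in §2 now give the result. ∎

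*Proof of Proposition 4.1.* Let $E$ be obtained from $\bar S\times S^1$ by surgery on the circles $V\times S^1$ with the product framing. This is the double of the handlebody $S\times[0,1]$. For $a\in\mathcal S^0$, put
$$J(a)=RT_r(E,a)/RT_r(E).$$
Since $E$ is a connected sum of $O(|\tau|)$ copies of $S^1\times S^2$, the denominator has modulus $r^{O(|\tau|)}$.

The surgery and trace formulas of [BHMV] express $J(a)$ as a linear combination of the traces of $\rho_{\mathbf n}(a)$. The number of terms, the coefficients, and the dimensions of the representations are all at most $r^{O(|\tau|)}$. By Lemma 4.3,
$$|J(a)|\le r^{O(|\tau|)}\|a\|_\tau.\tag{5}$$

For two colorings of the same triangulation, the standard orthogonality formula [BHMV] reads
$$J(s_cs_{c'})=\delta_{cc'}\prod_e[c(e)+1]^{-1}.$$
Inside $RT_r$, the recoupling formula [KL] expresses the $s_c$ of one triangulation in terms of those of a flipped triangulation. Its coefficients are the entries of the flip matrix. So for colorings $c$ of $\tau_0$ and $c'$ of $\tau_n$,
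$$m_{cc'}=J(s_cs_{c'})\prod_{e\in\tau_n}[c'(e)+1].$$
By (5) and Lemma 4.2,
$$|m_{cc'}|\le r^{O(|\tau_0|)}\,\|s_c\|_{\tau_0}\,\big(r^{O(1)}e^{rv_3/2\pi}\big)^n\,\|s_{c'}\|_{\tau_n}.$$
Lemma 4.4 finishes the proof. ∎

## 5. A model manifold

Let $(X,\mathcal T)$ be a closed connected triangulated 3-manifold. A *chart* on a triangulated 3-manifold $N$ is a set of tetrahedra, called *good*, together with a locally injective simplicial map from their union to $X$.

The *degree* $\delta$ of the chart is the largest number of good tetrahedra over one tetrahedron of $\mathcal T$. Its *defect* $b$ is the number of tetrahedra that are not good, plus the number of triangles in $\partial N$.

The numbers of good lifts of two adjacent tetrahedra of $\mathcal T$ differ by at most $4b$. Hence
$$\text{every tetrahedron of }\mathcal T\text{ has at least }\delta-C_Xb\text{ good lifts}.\tag{6}$$
Here and below, $C_X$ denotes a constant depending only on $(X,\mathcal T)$.

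**Proposition 5.1.** *For every $\varepsilon>0$ there is a closed hyperbolic 3-manifold $X$, with a triangulation $\mathcal T$ by embedded simplices, such that every $N$ with a chart satisfies*
$$\beta(N)\le(1+\varepsilon)\,\delta\operatorname{Vol}(X)+C_Xb.$$

*Proof.* **Construction of $X$.** The figure-eight knot complement has volume $2v_3$. It is the mapping torus of $\psi=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ on the once-punctured torus. Two flips take the triangulation with edges $(1,0),(0,1),(1,1)$ to its image under $\psi$.

Replace the puncture by a cone point of order $n$, and call the resulting mapping torus $O_n$. By Thurston's Dehn filling theorem, $O_n$ is hyperbolic for large $n$, and $\operatorname{Vol}(O_n)\to2v_3$.

The orbifold group of the fiber has a torsion-free characteristic subgroup of finite index $d$ inside the kernel of its natural map to $(\mathbb Z/2)^2$. Let $\bar S$ be the corresponding closed surface, and let $\tilde\psi$ be a lift of $\psi$. Let $X$ be the mapping torus of $\tilde\psi^m$. Then
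$$\operatorname{Vol}(X)=dm\operatorname{Vol}(O_n).$$

The lifted triangulation $\tau_0$ of $\bar S$ has $2d$ triangles, and $2dm$ flips take it to $\tilde\psi^m(\tau_0)$. Label the vertices by $\mathbb Z^2/2\mathbb Z^2$, using the branched cover $\bar S\to\mathbb R^2/2\mathbb Z^2$. Every edge that occurs is a lift of a primitive vector. So all the triangulations in the sequence are proper.

Triangulate $\bar S\times[0,2]$ by two layers of prisms, using the order of the labels to divide each prism into three tetrahedra. This gives $12d$ tetrahedra. Attach the $2dm$ flip tetrahedra in order on top of $S_0=\bar S\times\{2\}$, and glue the final surface to the bottom. This is $\mathcal T$. Each tetrahedron has four distinct vertices, so it is embedded.

**Finding flips in $N$.** Let $R$ consist of the faces of good tetrahedra that lie over $S_0$. There are at most $4d\delta$ of them. Glue two of these triangles along a side whenever they share that edge in $N$, and make no further identifications. By local injectivity, this makes $R$ an oriented surface, possibly with boundary, with a proper triangulation.

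Run through the flip tetrahedra of $\mathcal T$ in order. Whenever a good lift has both lower faces in the current $R$, replace them by its upper faces, and call that lift *used*.

The edges of $S_0$ and the edges created by the flips are all distinct in $X$. By local injectivity, the edges that ever occur in $R$ are therefore distinct in $N$. In particular, the two lower faces of a used tetrahedron are adjacent in $R$, so each replacement is a flip of proper triangulations.

A good lift of a flip tetrahedron is used if all tetrahedra within distance $2dm$ of it in the dual graph are good and have no boundary face. This follows by induction on the order of the flips. So all but $C_Xb$ of the good lifts of flip tetrahedra are used.

**The estimate.** Suppose that an edge is created by one used flip and removed by another. Then used tetrahedra form a closed cycle around it. Hence it is an interior edge of $N$ that lies in no other tetrahedron.

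Fix the colors of all other edges. Sum the product of the weights of the used tetrahedra and of these enclosed edges over the remaining colors. Up to factors $[c(e)+1]$, the result is an entry of a product of at most $2dm\delta$ flip matrices. Bound it by Proposition 4.1. Bound the other tetrahedra, of which there are at most $12d\delta+C_Xb$, by (2). If $N$ has $t$ tetrahedra, we obtain
$$\frac{2\pi}r\log|Z_r(N,c)|\le d\delta\,(2mv_3+8\pi C_0+12v_8)+C_Xb+O\Big(\frac{t\log r}r\Big).$$

The chart lifts to every finite cover of $N$, and $\delta,b,t$ are multiplied by the degree. So
$$\beta(N)\le\frac{2v_3+(8\pi C_0+12v_8)/m}{\operatorname{Vol}(O_n)}\,\delta\operatorname{Vol}(X)+C_Xb.$$
Take $n$ and $m$ large. ∎

## 6. Hyperbolic manifolds with free fundamental group

A *polyhedron* in a complete hyperbolic 3-manifold will mean a compact connected 3-dimensional submanifold $H$ whose boundary is triangulated by geodesic triangles of diameter at most 1.

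For a boundary triangle $\Delta$, let $\nu(\Delta)$ be the number of triangles in the preimage of $\partial H$ in $\mathbb H^3$ that come within distance 1 of a fixed lift of $\Delta$.

**Proposition 6.1.** *For every $\varepsilon>0$ there is a nondecreasing function $\varphi_\varepsilon:\mathbb N\to\mathbb N$ with the following property. If $Q$ is a complete hyperbolic 3-manifold with finitely generated free fundamental group, then every polyhedron $H\subset Q$ satisfies*
$$\beta(H)\le(1+\varepsilon)^2\operatorname{Vol}(H)+\sum_{\Delta\subset\partial H}\varphi_\varepsilon(\nu(\Delta)).$$

*Proof.* Take $(X,\mathcal T)$ from Proposition 5.1. By uniqueness of PL structures in dimension three, we may assume that $\mathcal T$ has a subdivision into geodesic simplices of diameter less than $1/10$. Call these simplices *fine*, and those of $\mathcal T$ *coarse*.

Write $X=\Gamma\backslash\mathbb H^3$, $Q=F\backslash\mathbb H^3$ and $G=PSL_2(\mathbb C)$. Let $s_1,\dots,s_\ell$ be a basis of $F$. Let $\mathcal U$ be a neighborhood of $1\in G$, to be taken small.

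**Step 1: a finite approximation, following [Bo].** The group $F$ acts on the right on the compact space $\Gamma\backslash G$, preserving Haar measure $\mu$. Partition this space into finitely many small Borel sets $A_a$, and choose $y_a\in A_a$. The numbers $m_a=\mu(A_a)$ and $m^i_{ab}=\mu(A_as_i\cap A_b)$ satisfy
$$\sum_bm^i_{ab}=m_a=\sum_bm^i_{ba}.$$
This homogeneous rational system has a nonnegative integer solution with the same support.

Using that solution, take a set with $m_a$ elements of type $a$. Let $s_i$ act by a permutation that sends $m^i_{ab}$ elements of type $a$ to elements of type $b$. Put $y(\omega)=y_a$ for $\omega$ of type $a$. If the partition is fine enough, then
$$y(\omega s_i)=y(\omega)\,c(\omega,s_i)\quad\text{for some }c(\omega,s_i)\in s_i\,\mathcal U.$$
Since $F$ is free, $c$ extends to a cocycle: $c(\omega,\gamma\gamma')=c(\omega,\gamma)c(\omega\gamma,\gamma')$.

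Fix $\omega_0$, with stabilizer $F'$, and write $y(\omega_0)=\Gamma g_0$. Put $u(\gamma)=g_0\,c(\omega_0,\gamma)$. Then $h(\gamma')=u(\gamma')g_0^{-1}$ defines a homomorphism $F'\to\Gamma$, and
$$u(\gamma'\gamma)=h(\gamma')u(\gamma)\qquad(\gamma'\in F',\ \gamma\in F).$$
For each fixed $\alpha\in F$, as $\mathcal U$ shrinks,
$$u(\gamma)^{-1}u(\gamma\alpha)\to\alpha\quad\text{uniformly in }\gamma.\tag{7}$$
Let $H'$ be the preimage of $H$ in $F'\backslash\mathbb H^3$. It is a free cover of $H$.

**Step 2: an almost isometric immersion.** Let $\tilde H\subset\mathbb H^3$ be the preimage of $H$. Fix $R>10$ larger than ten times the diameter of any lifted coarse tetrahedron. Choose a smooth compactly supported $\chi\ge0$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$ on the $R$-neighborhood of $\tilde H$.

On that neighborhood, working in the hyperboloid model, define $f(x)$ as the radial projection to the hyperboloid of
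$$\sum_{\gamma\in F}\chi(\gamma^{-1}x)\,u(\gamma)\gamma^{-1}x .$$
Then $f(\gamma'x)=h(\gamma')f(x)$ for $\gamma'\in F'$. By (7), the maps $x\mapsto u(\gamma)^{-1}f(\gamma x)$ tend to the identity in $C^1$ on compact sets, uniformly in $\gamma$. So for small $\mathcal U$, the restriction of $f$ to each ball $B(x,R)$ with $x\in\tilde H$ is an embedding, as close as we like to an isometry.

Use $f$ to pull back the coarse tetrahedra, with their fine subdivisions. Keep those that come within $R/2$ of $\tilde H$. Replace each fine simplex by the geodesic simplex with the same vertices.

In each ball $B(x,R)$, the result is an arbitrarily small perturbation of the vertices of a geodesic triangulation with finitely many shapes. So for small $\mathcal U$ it is again a triangulation. It descends to a coarse triangulation of a neighborhood of $H'$, with a geodesic fine subdivision and a locally injective simplicial map to $X$. We may assume that the fine simplices have diameter less than $1/5$. We may also assume that each coarse tetrahedron has at least $(1+\varepsilon)^{-1}$ times the volume of its image.

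**Step 3: fitting the boundary.** Work equivariantly in $\mathbb H^3$. Cut each fine tetrahedron by the planes of the boundary triangles that meet it, and by the perpendicular planes through their sides. Take common refinements on shared faces and edges. Triangulate the resulting cells by coning, in order of increasing dimension.

Use this subdivision on the coarse tetrahedra that meet $\partial H'$. Subdivide every other coarse simplex that has a subdivided face by coning its boundary. Leave the rest unchanged. Now $H'$ is a subcomplex.

Attach a collar $\partial H'\times[0,1]$ to restore the original boundary triangulation. Triangulate the collar by coning the prisms over the original simplices. Declare the unchanged coarse tetrahedra in $H'$ to be good. This is a chart on $H'$.

We bound its defect. A triangle $\Delta$ meets at most $C_X$ coarse tetrahedra. Each of these has at most $C_X$ neighbors and $C_X$ fine simplices. The triangles that meet a given fine tetrahedron or its neighbors are pairwise within distance 1. So if $\Delta$ is one of them, that fine tetrahedron is cut into a number of pieces bounded in terms of $X$ and $\nu(\Delta)$. The conings and the collar multiply these counts by bounded factors. Hence
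$$b\le\sum_{\Delta\subset\partial H'}\varphi(\nu(\Delta))$$
for a nondecreasing function $\varphi$ that depends only on the model.

**Step 4: conclusion.** The good tetrahedra have disjoint interiors in $H'$. By (6),
$$(\delta-C_Xb)\operatorname{Vol}(X)\le(1+\varepsilon)\operatorname{Vol}(H').$$
Proposition 5.1 now gives $\beta(H')\le(1+\varepsilon)^2\operatorname{Vol}(H')+C_Xb$. The numbers $\nu(\Delta)$ are unchanged by passing to $H'$. Divide by the degree of $H'\to H$ and apply Proposition 3.2. ∎

## 7. Proof of Theorem 2.2

Fix $\varepsilon>0$.

### The closed case

Choose a fiber $\Sigma\subset M$ that is a subcomplex of a geodesic triangulation with simplices of diameter at most 1. Let $\nu_0$ bound the number of triangles of its preimage in $\mathbb H^3$ within distance 1 of any one of them.

Cut the $k$-fold cyclic cover of $M$ along one lift of $\Sigma$. This gives $N_k\cong\Sigma\times[0,1]$, with $2|\Sigma|$ boundary triangles. By Proposition 3.2 and Lemma 2.1,
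$$k\,\beta(M)\le\beta(N_k).$$

Fix $k$. Choose a piecewise geodesic annulus in $N_k$ isotopic to the product of a nonseparating curve with $[0,1]$. Take the $m$-fold cyclic cover dual to this annulus, and cut it along one lift. Call the result $H_{k,m}$.

To make this cut, we subdivide the boundary only near that lift. For large $m$, this takes a number of Pachner moves independent of $m$. Thus
$$m\,\beta(N_k)\le\beta(H_{k,m})+O_k(1).$$

The group $\pi_1H_{k,m}$ is free and injects into $\pi_1M$. So $H_{k,m}$ is a polyhedron in the corresponding cover of $M$, and its volume is $km\operatorname{Vol}(M)$.

Its boundary consists of at most $2m|\Sigma|$ triangles with $\nu\le\nu_0$, and $O_k(1)$ triangles near the two cut annuli with $\nu=O_k(1)$. Proposition 6.1 gives
$$km\,\beta(M)\le(1+\varepsilon)^2km\operatorname{Vol}(M)+2m|\Sigma|\,\varphi_\varepsilon(\nu_0)+O_k(1).$$
Divide by $km$. Let $m\to\infty$, then $k\to\infty$, and then $\varepsilon\to0$. This gives $UTV(M)=\beta(M)\le\operatorname{Vol}(M)$.

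### The cusped case

Let $\Sigma$ be the fiber, and fix $a>0$. Choose cusp neighborhoods whose boundary tori have total area at most $a$, and whose lifts to $\mathbb H^3$ are pairwise at distance at least 10. By residual finiteness, there is a finite cover $M_1\to M$, of degree $d$, in which all the lifted tori have Euclidean systole at least 10.

On each of these tori, take a Delaunay triangulation of a maximal $1/4$-separated set. There are at most $41da$ triangles in total, with sides of length at most $1/2$. Replace each by the geodesic triangle with the same vertices.

In the upper half-space model, the new surfaces are graphs over the horospheres. So they are embedded tori, and they bound a polyhedron $K$ that is a compact core of $M_1$. Its boundary triangles satisfy $\nu\le\nu_1$, where $\nu_1$ is an absolute constant.

Let $\Sigma_1\subset K$ be a piecewise geodesic connected fiber of the lifted fibration. Say it covers $\Sigma$ with degree $d_1$, and write $d=d_1d_2$. Let $H_k$ be the union of $k$ consecutive fundamental domains in the infinite cyclic cover of $K$.

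Then $H_k$ is a polyhedron in $\pi_1\Sigma_1\backslash\mathbb H^3$, and $\pi_1\Sigma_1$ is free. We retain the lifted triangulation of $\partial K$ except near the two ends of $H_k$. By Proposition 6.1,
$$\beta(H_k)\le(1+\varepsilon)^2kd\operatorname{Vol}(M)+41\,kda\,\varphi_\varepsilon(\nu_1)+O(1).\tag{8}$$
Here and below, $O(1)$ is independent of $k$.

The double $DM$ fibers with fiber $D\Sigma$. Cut its $kd_2$-fold cyclic cover along a lift of a fixed triangulated fiber, obtaining $N_k\cong D\Sigma\times[0,1]$. Then $kd_2\,\beta(DM)\le\beta(N_k)$.

Folding the double gives a homomorphism from $\pi_1N_k$ to the free group $\pi_1\Sigma$. Pulling back $\Sigma_1\to\Sigma$ gives a free cover $N_k'\to N_k$ of degree $d_1$.

The manifold $N_k'$ is the union of two copies of $H_k$ along $\partial\Sigma_1\times[0,1]$. The two descriptions give two triangulations of $\partial N'_k$. They differ by $O(1)$ Pachner moves, because the data at each end do not depend on $k$. Hence
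$$kd\,\beta(DM)\le d_1\beta(N_k)=\beta(N_k')\le2\beta(H_k)+O(1).$$
Combine this with (8), and let $k\to\infty$. Then
$$UTV(M)\le\tfrac12\beta(DM)\le(1+\varepsilon)^2\operatorname{Vol}(M)+41a\,\varphi_\varepsilon(\nu_1).$$
Let $a\to0$, and then $\varepsilon\to0$. This proves Theorem 2.2, and with it Theorem A and Corollary C. ∎

## 8. Proof of Theorem B

As in [DK], we use a net in the thick part, an idea due to Jørgensen and Thurston. We count more efficiently, and Proposition 3.2 lets us use a much larger Margulis number.

We need the following facts about Matveev's complexity $c$ of compact 3-manifolds [Ma].

- It is at most the number of true vertices of any simple spine.
- It is unchanged by removing balls, and is additive under disjoint union and connected sum.
- It does not increase under cutting along spheres or incompressible surfaces.
- For a finite-volume hyperbolic manifold, it is the least number of tetrahedra in a closed or ideal triangulation.

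Put $\mu=1.098<\log3$.

**Lemma 8.1.** *Let $M$ be a finite-volume hyperbolic 3-manifold with a Margulis number greater than $\mu$. Then $UTV(M)\le4881\operatorname{Vol}(M)$.*

*Proof.* Let $M_0$ be the set of points at which every essential loop has length at least $\mu$. Its complement is a disjoint union of tubes and cusps. Let $P$ be a maximal $\mu$-separated subset of $M_0$. Its preimage $\tilde P\subset\mathbb H^3$ is also $\mu$-separated.

A ball of radius $s$ has volume $V(s)=\pi(\sinh2s-2s)$. We have $V(\mu/2)>0.736$ and $V(5\mu/2)/V(\mu/2)<494$. Hence $|P|\le\operatorname{Vol}(M)/0.736$, and each point of $\tilde P$ has at most 492 others within distance $2\mu$.

Choose a generic $s<\mu$ such that the open $s$-balls about $P$ cover $M_0$. The union $W$ of the closed $s$-balls is a compact 3-manifold with $M_0$ in its interior. Its boundary is transverse to the Voronoi decomposition of $P$.

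Remove small balls about the Voronoi vertices in $W$, obtaining $W'$. Let $Y$ be the union of $\partial W'$ and the part of the Voronoi 2-skeleton in $W'$. The components of $W'\setminus Y$ are open balls. So $Y$ is a spine of $W$ with some balls removed.

By convexity, each Voronoi edge meets $W'$ in at most one arc. If $k$ faces meet along this arc, it is dual to a Delaunay $k$-gon. Triangulate that polygon, and split the arc accordingly into $k-2$ triple lines. This turns $Y$ into a simple spine whose true vertices are the ends of these triple lines. There are therefore two true vertices for each triangle.

In $\mathbb H^3$, these triangles form an embedded geodesic 2-complex with edges shorter than $2\mu$. The link of a vertex is a simple planar graph with at most 492 vertices. So it has at most $3\cdot490$ edges. There are thus at most $490|P|$ triangles in $M$, and
$$c(W)\le980\,|P|\le1332\operatorname{Vol}(M).$$

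Now consider each Margulis tube. If its boundary compresses in the part of $W$ inside the tube, add to $M_0$ a neighborhood of a compressing disc. This disc is necessarily a meridian disc. Otherwise, put the core of the tube into a link $L$.

The resulting submanifold $W_0\subset W$ is the exterior of $L$ with some balls removed. The complement of a geodesic link is hyperbolic [Ko]. So $\partial W_0$ consists of spheres and of tori that are incompressible on both sides. Hence
$$c(M\setminus L)=c(W_0)\le c(W).$$
Lemma 2.1(c) finishes the proof, since $1332\,v_8<4881$. ∎

*Proof of Theorem B.* By (1), we may assume that $M$ is hyperbolic.

Suppose first that there is a surjection $\alpha:\pi_1M\to\mathbb Z$, as there always is when $M$ has cusps. Fix $\mu'$ with $\mu<\mu'<\log3$. By the $\log 3$ theorem of Culler and Shalen, in the form stated in [FPS, Theorem 2.2], $\mu'$ is a Margulis number for every infinite-volume hyperbolic 3-manifold.

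Suppose that noncommuting $x,y\in\pi_1M$ both move some point of $\mathbb H^3$ by less than $\mu'$. That point cannot lie deep in a cusp, so it projects into a fixed compact subset of $M$. Hence $|\alpha(x)|,|\alpha(y)|\le k_0$, for some $k_0$ depending only on $M$ and $\alpha$.

The elements $x,y$ cannot both lie in $\ker\alpha$, which has infinite covolume. So for $k>k_0$, they cannot both lie in $\alpha^{-1}(k\mathbb Z)$. Thus $\mu'$ is a Margulis number for the $k$-fold cyclic cover. By Lemma 8.1 and Proposition 3.2,
$$LTV(M)\le UTV(M)\le4881\operatorname{Vol}(M)\le5000\,\|M\|.\tag{9}$$

Now let $M$ be any closed hyperbolic 3-manifold. By [GT], either $M$ is the manifold Vol3, or it contains a closed geodesic $\gamma$ with an embedded tube of radius $R=\frac12\log3$.

The manifold Vol3 has Gromov norm 1. It is a Dehn filling of the census manifold m007, which has three ideal tetrahedra. So Lemma 2.1(c) settles that case.

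In the other case, [AST, Theorem 10.1] gives
$$\operatorname{Vol}(M\setminus\gamma)\le\coth^3(2R)\Big(\operatorname{Vol}(M)+\frac{\operatorname{Vol}(\text{tube})}{\cosh2R}\Big)\le\frac{25}8\operatorname{Vol}(M).$$
Dehn filling does not increase $LTV$. Applying (9) to $M\setminus\gamma$, we conclude that
$$LTV(M)\le4881\cdot\tfrac{25}8\,v_3\|M\|\le15500\,\|M\|.\qquad∎$$
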